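\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\artanh}{artanh}

\title{Stripe domains and the sharp ground state energy of thin ferromagnetic films with perpendicular anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy of a thin ferromagnetic film with perpendicular anisotropy, with its sharp constant, from the three-dimensional micromagnetic model. The result is uniform in the size of the film and in the ratio of its thickness to the domain wall width. We show that in large films all states of asymptotically minimal energy converge locally to straight, equidistant stripes of an explicit width. At the onset of domain formation we identify the $\Gamma$-limit of the energy and the asymptotically exact size at which the single domain state ceases to be minimal. This sharpens the scaling laws of Kn\"upfer, Muratov and Nolte.
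\end{abstract}

\tableofcontents

\section{Introduction}

A ferromagnetic film whose easy axis is normal to the film plane lowers its stray field energy by splitting into domains of opposite magnetization. Without an applied field these domains are typically stripes \cite{HS}. The known formulas for their width come from minimizing the energy among stripe patterns \cite{KE,KG,BSM}. Such a computation bounds the ground state energy from above, but does not exclude that bubbles, checkerboards or mazes do better. In this paper we prove the matching lower bound for thin films.

Consider a film of thickness $t$ and lateral period $\ell$, in units of the exchange length, with quality factor $Q>1$. Kn\"upfer, Muratov and Nolte \cite{KMN} studied its micromagnetic energy $E$ when both
\begin{equation}\label{kt}
\kappa:=\frac{t}{\sqrt{Q-1}}\qquad\text{and}\qquad\tau:=t\sqrt{Q-1}
\end{equation}
are small. They proved that domains appear when $\ell$ is of order $e^{2\pi/\kappa}/\sqrt{Q-1}$, and they determined the energy gained by domain formation up to a multiplicative constant. Brietzke and Kn\"upfer \cite{BK} obtained corresponding bounds for finite samples. The upper and lower bounds in these works do not match, so they do not single out a pattern. The next-order $\Gamma$-limit at the onset of domain formation is left open in \cite{KMN}.

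We assume only that $\kappa$ is small. We show that for $\kappa\to0$ and $\ell/S\to\infty$,
\begin{equation}\label{intro}
\frac{\min E}{\ell^2t}=1-\frac{2t}{\pi S}\,(1+o(1)),\qquad
S:=\Lambda(\tau)\,\frac{e^{2\pi/\kappa}}{\sqrt{Q-1}},
\end{equation}
uniformly in $\tau$. The function $\Lambda$ is given by the explicit integral \eqref{Lambda} and satisfies
\begin{equation}\label{Lambdalim}
\lim_{\tau\to0}\Lambda(\tau)=\Lambda(0)=\frac{\pi^2}{2}e^{-\gamma},\qquad
\lim_{\tau\to\infty}\frac{\Lambda(\tau)}{\tau}=\frac{\pi}{2\sqrt e},
\end{equation}
where $\gamma$ is Euler's constant. These two limits correspond to the stripe computations of \cite{BSM} and \cite{KG}, respectively. We also show that minimizers converge locally to stripes of width $S$, that domains first appear at $\ell=(2/e+o(1))S$, and that for $\ell\sim S$ the rescaled energy $\Gamma$-converges to a parameter-free sharp interface energy $G$.

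Energies of the type of $G$ were derived from sharp interface models with a cut-off by Muratov and Simon \cite{MS}; see also Kn\"upfer and Shi \cite{KS}, who work with the autocorrelation function, as we do. Stripe formation has been proved for one-dimensional systems \cite{GLL} and for interactions that decay faster than the dipolar one \cite{GS,DR}; for the dipolar Ising model see \cite{FG}. The closest result is due to Reggiani \cite{R1,R2}, who proved that lamellae minimize the isotropic sharp interface Ohta--Kawasaki and Yukawa energies at symmetric composition. In \cite{R1} the energy excess is written as the sum of a spectral defect and a translation defect, by means of a compactly supported radial kernel. Our lower bound for $G$ uses this mechanism: the identity \eqref{cert} is Reggiani's Yukawa certificate, integrated over the screening parameter.

The main new difficulty is the diffuse wall. The wall energy and the stray field energy cancel to leading order, and a relative error of order $\kappa$ in either of them changes the constant in \eqref{intro}. In particular, the constant depends on the inner structure of the wall. We must therefore show that no transition layer, however curved or incomplete, gains more than a flat Bloch wall, up to errors of smaller order. This is the content of Lemma~\ref{le:wall}. The other new ingredients are a reduction to two dimensions that remains valid for films much thicker than the walls, and a second certificate, adapted to small tori, which yields the onset.

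\paragraph{Notation:} We write $x=(x',x_3)$ for $x\in\R^3$, and $\T^2_L=\R^2/L\Z^2$. Functions on a torus are identified with periodic functions. The symbol $\fint$ denotes an average, over the whole torus or film if no domain is indicated. Fourier coefficients are normalized by $\fint|u|^2=\sum_k|\widehat u_k|^2$. We set $\delta_zu=u(\cdot+z)-u$ and $\sinc r=r^{-1}\sin r$. A bar denotes the average over the thickness. The constants in $\lesssim$, $\sim$, $O(\cdot)$ and those called $C$ are universal unless stated otherwise. A \emph{stripe pattern of width $s$} is a function $\sign\sin(\pi(x\cdot n-c)/s)$ with $n\in\S^1$ and $c\in\R$. The set of stripe patterns of width $1$ is denoted by $\mathcal S$.

\section{Setting}

As in \cite{KMN}, for $m\in H^1(\T_\ell^2\times(0,t);\S^2)$ we let
\begin{equation}
E[m]=\int_{\T^2_\ell\times(0,t)}\big(|\nabla m|^2+Q|m'|^2\big)\dd x+\int_{\T^2_\ell\times\R}|h|^2\dd x .
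\end{equation}
Here $m$ is extended by zero, and $h=h[m]\in L^2$ solves $\nabla\times h=0$ and $\nabla\cdot(h+m)=0$. Minimizers exist by the direct method, and $E[\pm e_3]=\ell^2t$. With $\kappa$, $\tau$ and $S$ from \eqref{kt} and \eqref{intro}, we put
\begin{equation}\label{I}
L:=\frac\ell S,\qquad b:=S\sqrt{Q-1}=\Lambda(\tau)e^{2\pi/\kappa},\qquad
I[m]:=\frac{\pi S}{2t}\,\frac{E[m]-\ell^2t}{\ell^2t}.
\end{equation}
Thus $L$ is the period in units of $S$, and $b$ is $S$ in units of the wall width.

\subsection{The limit energy $G$}

For $u\in BV(\T^2_L;[-1,1])$ and $r>0$ define
\[
\rho[u]:=\frac12\fint|\nabla u|,\qquad
W_u(r):=\fint_{\S^2}\fint|\delta_{r\omega'}u|^2\dd x\dd\omega,\qquad
B_u(r):=2r\rho[u]-W_u(r).
\]
If $u=\pm1$, then $\rho[u]$ is the wall length per unit area. We average over $\S^2$ rather than $\S^1$ because $\omega'\cdot n$ is then uniformly distributed on $[-1,1]$ for every $n\in\S^1$. This fact and the inequalities $\frac12\fint|\delta_zu|^2\le\fint|\delta_zu|\le\fint|z\cdot\nabla u|$ give
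\begin{equation}\label{W}
W_u(r)=2\sum_k\big(1-\sinc(r|k|)\big)|\widehat u_k|^2,\qquad 0\le B_u(r)\le 2r\rho[u].
\end{equation}
Moreover, $|W_u-W_v|\le8\fint|u-v|$. With $c_0:=2\sqrt e/\pi>1$ and $0<\delta<1$, let
\begin{equation}\label{Gd}
\begin{aligned}
G_\delta[u]&:=\rho[u]\log\frac{c_0}{\delta}-\frac12\int_\delta^\infty\frac{W_u}{r^2}\dd r\\
&\phantom{:}=\rho[u]\log c_0+\frac12\int_\delta^1\frac{B_u}{r^2}\dd r-\frac12\int_1^\infty\frac{W_u}{r^2}\dd r .
\end{aligned}
\end{equation}
This quantity increases as $\delta$ decreases. For $u\in BV(\T^2_L;\{\pm1\})$ we define
\[
G[u]:=\lim_{\delta\to0}G_\delta[u]\in\R\cup\{+\infty\}.
\]
For $s>\delta$, a change of variables gives
\begin{equation}\label{scal}
G_\delta[u]=\frac1sG_{\delta/s}[u(s\,\cdot)]-\rho[u]\log s,\qquad \rho[u(s\,\cdot)]=s\rho[u],
\end{equation}
and the same holds for $G$ and every $s>0$.

\subsection{Identification of the stripe width}

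Measure lengths in units of the wall width $(Q-1)^{-1/2}$. We will see in Section~\ref{sec:red} that $I$ is then well approximated by $\frac{\pi b}{2\kappa}\Phi$, where
\begin{equation}\label{Phi}
\Phi[m]:=\fint\big(|\nabla m|^2+1-m_3^2\big)-\frac\kappa\pi\int_0^\infty\frac{W_{m_3}(r)}{r^2+\tau^2}\dd r
\end{equation}
is defined for $\S^2$-valued $H^1$ maps on a two-dimensional torus. We allow $\tau=0$ in \eqref{Phi}.

A flat Bloch wall $m_3=\tanh x_1$ contributes $4$ per unit length to the first term of $\Phi$. Its contribution to $W_{m_3}(r)$ per unit length is
\[
w(r):=\int_0^1g(rc)\dd c,\qquad g(x):=\int_\R(\tanh(y+x)-\tanh y)^2\dd y=4(x\coth x-1).
\]
We define
\begin{equation}\label{Lambda}
\Lambda(\tau):=\frac{\pi}{2\sqrt e}\lim_{R\to\infty}R\,\exp\Big(-\frac12\int_0^R\frac{w(r)}{r^2+\tau^2}\dd r\Big),\qquad\tau\ge0 .
\end{equation}
Lemma~\ref{le:Lambda} in the appendix proves \eqref{Lambdalim}, as well as
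\begin{equation}\label{wint}
\Lambda(\tau)\sim1+\tau,\qquad
\int_0^R\frac{w(r)}{r^2+\tau^2}\dd r=2\log\frac{R}{c_0\Lambda(\tau)}+O\Big(\frac{1+\tau}{R}\Big)\quad\text{for }R\ge1+\tau .
\end{equation}
For widely spaced and nearly flat walls one expects $W_{m_3}\approx\rho[m_3]\,w$ at short distances. Since $4=\frac{2\kappa}\pi\log(b/\Lambda)$, this suggests $\frac{\pi b}{2\kappa}\Phi[m]\approx G[\sign m_3(b\,\cdot)]$. Stripes of width $s$ will be seen to have energy $G=-s^{-1}\log(es)$. This is smallest for $s=1$, which explains the definition of $S$.

\section{Main results and overview of the proof}

\subsection{Results for the full energy $E$}

The error in our lower bound is measured by
\[
\eta:=\kappa+\min\{\kappa^{1/3},t^2\}.
\]
We always have $\eta\lesssim\kappa^{1/3}$ for $\kappa\le1$. In the regime of \cite{KMN} we have $\eta\sim\kappa$, since $t^2=\kappa\tau$.

\begin{theorem}[Ground state energy]\label{th:energy}
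There are universal constants $\kappa_0,C>0$ such that for all $\ell,t>0$ and $Q>1$ with $\kappa\le\kappa_0$,
\[
-1-C\eta\le\min I\le-1+C(\kappa+L^{-2}).
\]
The term $L^{-2}$ can be omitted if $L/2$ is the length of a vector in $\Z^2$.
\end{theorem}

This proves \eqref{intro}. For $\kappa,\tau\to0$ and $L\to\infty$, both constants in \cite[Theorem 3.2]{KMN} can therefore be replaced by $4e^\gamma/\pi^3+o(1)$. For large $\tau$, which is excluded there, the scaling law itself changes by the factor $1/\tau$.

The next theorem identifies the pattern. It applies to minimizers whenever $L_n\to\infty$.

\begin{theorem}[Stripe formation]\label{th:stripes}
Let $(\ell_n,t_n,Q_n)$ and $m_n$ be such that $\kappa_n\to0$ and $I[m_n]\to-1$. Then $\frac12S_n\fint|\nabla'm_{n,3}|\to1$, and for every $R>0$,
\[
\fint_{\T^2_{L_n}}\Big(\inf_{U\in\mathcal S}\fint_{\{|y-x|<R\}\times(0,t_n)}|m_n(S_ny,z)-U(y)e_3|\dd y\dd z\Big)\dd x\to0 .
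\]
\end{theorem}

In other words, the wall length per unit area is $(1+o(1))/S$, and around all but a vanishing fraction of the points the magnetization is close to straight stripes of width $S$.

The following two theorems concern films whose size is comparable to $S$.

\begin{theorem}[Onset of domain formation]\label{th:onset}
For every $\theta>0$ there is $\kappa_\theta>0$ such that the following holds for $\kappa\le\kappa_\theta$. If $L\le2/e-\theta$, then $\pm e_3$ are the only minimizers of $E$. If $L\ge2/e+\theta$, then $\min E<E[\pm e_3]$.
\end{theorem}

\begin{theorem}[$\Gamma$-convergence]\label{th:gamma}
Let $\kappa_n\to0$ and $L_n\to L\in(0,\infty)$, with $\tau_n$ arbitrary. Write $m_n\to u$ if $m_n(\ell_nx/L,t_nz)\to u(x)e_3$ in $L^1(\T^2_L\times(0,1))$.
\begin{enumerate}
\item[(i)] If $\sup_nI[m_n]<\infty$, then $m_n\to u$ along a subsequence, for some $u\in BV(\T^2_L;\{\pm1\})$.
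\item[(ii)] If $m_n\to u\in BV(\T^2_L;\{\pm1\})$, then $\liminf I[m_n]\ge G[u]$.
\item[(iii)] For every $u\in BV(\T^2_L;\{\pm1\})$ there are $m_n\to u$ with $\limsup I[m_n]\le G[u]$.
\end{enumerate}
\end{theorem}

\subsection{Results for the simplified energies $G$ and $F$}

By Theorem~\ref{th:gamma}, minimizers of $E$ converge along subsequences to minimizers of $G$. We can describe the latter in the following cases.

\begin{theorem}[Minimizers of the limit energy]\label{th:G}
Let $L>0$ and $u\in BV(\T^2_L;\{\pm1\})$.
\begin{enumerate}
\item[(i)] We have $G[u]\ge-1$, with equality if and only if $u\in\mathcal S$.
\item[(ii)] If $L<2/e$, the only minimizers of $G$ are the constants $\pm1$.
\item[(iii)] If $2/e<L\le2$, then $\min G=-\frac2L\log\frac{eL}2$. The minimizers are exactly the stripe patterns of width $L/2$ parallel to a coordinate axis.
\end{enumerate}
\end{theorem}

Our arguments also apply to the reduced energy of \cite{KMN},
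\[
F_{\eps,\lambda}[m]=\int_{\T_1^2}\Big(\frac\eps2|\nabla m|^2+\frac{1-m_3^2}{2\eps}\Big)\dd x-\frac{\lambda}{|\log\eps|}\int_{\T_1^2}|\nabla^{1/2}m_3|^2\dd x .
\]
Its critical parameter is $\lambda_c=\pi/2$. The case $\beta=0$ of item (ii) below answers the question raised after \cite[Theorem 3.7]{KMN}.

\begin{theorem}[Reduced energy]\label{th:F}
Let $0<\eps<1$.
\begin{enumerate}
\item[(i)] For $\lambda_c<\lambda\le\frac14\kappa_0|\log\eps|$,
\[
\min F_{\eps,\lambda}=-\frac{8e^\gamma}{\pi^3}\,\frac{\lambda\,\eps^{\frac{\lambda_c-\lambda}\lambda}}{|\log\eps|}
\Big(1+O\Big(\frac\lambda{|\log\eps|}+\eps^{2\frac{\lambda-\lambda_c}\lambda}\Big)\Big).
\]
\item[(ii)] Let $\lambda=\lambda_c(1+\beta/|\log\eps|)$ with $\beta\in\R$ fixed, and let $L=2e^{\beta+\gamma}/\pi^2$. As $\eps\to0$, the functionals $|\log\eps|F_{\eps,\lambda}$ $\Gamma$-converge in $L^1$. The limit equals $2L\,G[m_3(\cdot/L)]$ on $BV(\T^2_1;\{\pm e_3\})$ and $+\infty$ elsewhere.
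\item[(iii)] Let $\lambda$ be as in (ii) and $\beta_c:=2\log\pi-\gamma-1$. For small $\eps$, the minimizers are $\pm e_3$ if $\beta<\beta_c$, and they are not constant if $\beta>\beta_c$.
\end{enumerate}
\end{theorem}

\begin{rmk}
Our description of multidomain states is asymptotic. We do not prove that minimizers of $E$ or $F_{\eps,\lambda}$ are exactly independent of one in-plane variable for fixed $\kappa>0$. We also do not determine the minimizers of $G$ when $L>2$ and no pattern in $\mathcal S$ fits the torus.
\end{rmk}

In Section~\ref{sec:wall} we compare $\Phi$ with $G_\kappa$ and $G$. Section~\ref{sec:G} treats the limit energy, and Section~\ref{sec:red} reduces $E$ to $\Phi$. These results are combined in Section~\ref{sec:proofs}.

\section{A sharp bound on the nonlocal term}\label{sec:wall}

Let $m$ be an $\S^2$-valued $H^1$ map on a two-dimensional torus of any size, and write $u=m_3$ and $\rho=\rho[u]$. Set $p:=|\nabla u|/(1-u^2)$ where $|u|<1$, and $p:=0$ elsewhere. The constraint $|m|=1$ implies $|\nabla m|^2\ge(1-u^2)p^2$. Since $2\rho=\fint(1-u^2)p$, we obtain
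\begin{equation}\label{D}
D:=\fint\big(|\nabla m|^2+1-u^2\big)-4\rho\ \ge\ \fint(1-u^2)(p-1)^2 .
\end{equation}

The interpolation inequalities of \cite{DKO} and \cite[Lemma 4.1]{KMN} separate small, intermediate and large distances and lose a constant inside the logarithm. We also separate scales, but we keep this constant by estimating pairs of level sets.

\begin{lem}\label{le:wall}
There is a universal $C_0>0$ such that for $\tau\ge0$, $0<\kappa\le\frac12$ and $R=(1+\tau)/\kappa$,
\[
\int_0^R\frac{W_u}{r^2+\tau^2}\dd r\le2\rho\log\frac R{c_0\Lambda(\tau)}+\int_R^{\kappa^{-C_0}R}\frac{B_u}{r^2}\dd r+C\big(\kappa\rho+D+\sqrt{\rho D}\big).
\]
\end{lem}

\begin{proof}
Let $P(s)$ be the perimeter of $\{u>s\}$ per unit area. By the coarea formula, $\int_{-1}^1P\dd s=2\rho$. We measure the variation of $P$ between levels by
\[
Y:=\int_{-1}^1|P(s)-\rho|\dd s .
\]
For $-1<s<s'<1$, let $A_z(s,s')$ be the fraction of points $x$ for which one of $u(x)$ and $u(x+z)$ is less than $s$ and the other is greater than $s'$. Then
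\begin{equation}\label{layer}
W_u(r)=2\iint_{s<s'}\fint_{\S^2}A_{r\omega'}(s,s')\dd\omega\dd s\dd s'.
\end{equation}

\emph{Step 1: $B_u$ controls $Y$.} For $\sigma\in\{s,s'\}$ we have $A_z\le\fint|\delta_z\one_{\{u>\sigma\}}|$. The spherical average of $A_{r\omega'}$ is therefore at most $\frac r2\min\{P(s),P(s')\}$. Hence
\[
W_u(r)\le\frac r2\int_{-1}^1\!\int_{-1}^1\min\{P(s),P(s')\}\dd s\dd s'
=2r\rho-\frac r4\int_{-1}^1\!\int_{-1}^1|P(s)-P(s')|\dd s\dd s' .
\]
By Jensen's inequality in $s'$, the last double integral is at least $2Y$. Thus
\begin{equation}\label{BY}
B_u(r)\ge\tfrac12rY\qquad\text{for all }r>0 .
\end{equation}

\emph{Step 2: A crossing inequality.} Put $y=\artanh u$, so that $|\nabla y|=p$ on $\{|u|<1\}$. Let $\alpha=\artanh s$, $\beta=\artanh s'$ and $d=\beta-\alpha$. We claim that
\begin{equation}\label{cross}
A_z(s,s')\le\fint\one_{\{\alpha<y<\beta\}}\Big(\frac{|z\cdot\nabla y|}{d}-1\Big)_+ .
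\end{equation}
For a.e.\ $x$, the function $\sigma\mapsto u(x+\sigma z)$ is locally absolutely continuous. Call a bounded component $J$ of $\{\sigma:\alpha<y(x+\sigma z)<\beta\}$ a \emph{crossing} if $y$ takes different values at its two endpoints. If the point $x+\sigma z$ is counted in $A_z$, then $[\sigma,\sigma+1]$ contains a crossing. A given crossing $J$ lies in $[\sigma,\sigma+1]$ for a set of $\sigma$ of measure $(1-|J|)_+$. Since $\int_J|z\cdot\nabla y|\dd\sigma\ge d$, we have
\[
(1-|J|)_+\le\int_J\Big(\frac{|z\cdot\nabla y|}d-1\Big)_+\dd\sigma .
\]
Sum over the crossings in $[0,n+1]$ and average over $x$. This bounds $nA_z$ by $n+1$ times the right hand side of \eqref{cross}, and $n\to\infty$ proves the claim.

\emph{Step 3: Comparison with a flat wall.} For $z=r\omega'$ we have $|z\cdot\nabla y|=rpc$, where $c$ is uniformly distributed on $[0,1]$. Moreover,
\[
\Big(\frac{rpc}d-1\Big)_+\le p\Big(\frac{rc}d-1\Big)_++(p-1)_+\one_{\{d<rp\}} .
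\]
We insert this and \eqref{cross} into \eqref{layer}. With $\dd\mu=\sech^2\alpha\,\sech^2\beta\dd\alpha\dd\beta$, we obtain
\begin{equation}\label{Wq}
W_u(r)\le\fint p\,q_r(y)+2\fint(p-1)_+N(y,rp),
\end{equation}
where
\[
q_r(y):=2\iint_{\alpha<y<\beta}\int_0^1\Big(\frac{rc}d-1\Big)_+\dd c\dd\mu,\qquad
N(y,\sigma):=\mu(\{\alpha<y<\beta,\ d<\sigma\}).
\]
The computation leading to \eqref{layer}, applied to $\tanh$ on the real line, shows that
\[
\int_\R q_r(y)\dd y=2\iint_{\alpha<\beta}\int_0^1(rc-d)_+\dd c\dd\mu=w(r).
\]
We have $N(y,\infty)=\sech^2y$, and $\sech^2\alpha\le e^2\sech^2y$ for $|\alpha-y|\le1$. Consequently $N(y,\sigma)\lesssim\min\{1,\sigma^2\}\sech^2y$, and
\begin{align*}
q_r(y)&\le2\iint_{\alpha<y<\beta,\ d<r}\frac rd\dd\mu\\
&=2N(y,r)+2r\int_0^r\frac{N(y,\sigma)}{\sigma^2}\dd\sigma\lesssim\min\{r,r^2\}\sech^2y .
\end{align*}
By the coarea formula, the first term in \eqref{Wq} equals $\int_\R P(\tanh y)q_r(y)\dd y$. Replacing $P$ by $\rho$ in this integral, we arrive at
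\begin{equation}\label{Ww}
W_u(r)\le\rho\,w(r)+C\min\{r,r^2\}\,Y+C\fint(1-u^2)(p-1)_+\min\{1,r^2p^2\}.
\end{equation}

\emph{Step 4: Integration in $r$.} We integrate \eqref{Ww} over $(0,R)$ against $(r^2+\tau^2)^{-1}$. The first term is given by \eqref{wint}. The second term contributes at most $CY|\log\kappa|$. By \eqref{BY}, this is at most $\int_R^{\kappa^{-C_0}R}B_u\,r^{-2}\dd r$ if $C_0=2C$. For the third term we use
\[
\int_0^\infty\frac{\min\{1,r^2p^2\}}{r^2}\dd r=2p,\qquad p(p-1)_+\le(p-1)^2+\sqrt p\,|p-1| .
\]
By \eqref{D} and the Cauchy--Schwarz inequality, it contributes at most $C(D+\sqrt{\rho D})$.
\end{proof}

\begin{proposition}[Lower bound]\label{pr:lower}
For $\kappa$ smaller than a universal constant and all $\tau\ge0$,
\[
\Phi[m]\ge\frac{2\kappa}{\pi b}\,G_\kappa[u(b\,\cdot)]+\frac34D-C\kappa^2\rho .
\]
\end{proposition}

\begin{proof}
Since $b\sim(1+\tau)e^{2\pi/\kappa}$, we have $\kappa^{-C_0}R\le\kappa b$ for small $\kappa$. Lemma~\ref{le:wall} and the identity $B_u+W_u=2r\rho$, used on $(R,\kappa b)$, give
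\[
\int_0^\infty\frac{W_u}{r^2+\tau^2}\dd r\le2\rho\log\frac{\kappa b}{c_0\Lambda}+\int_{\kappa b}^\infty\frac{W_u}{r^2}\dd r+C\big(\kappa\rho+D+\sqrt{\rho D}\big).
\]
The local part of $\Phi$ equals $4\rho+D$, and $4=\frac{2\kappa}\pi\log(b/\Lambda)$. Therefore
\[
\Phi[m]\ge\frac{2\kappa}\pi\Big(\rho\log\frac{c_0}\kappa-\frac12\int_{\kappa b}^\infty\frac{W_u}{r^2}\dd r\Big)+D-C\kappa\big(\kappa\rho+D+\sqrt{\rho D}\big).
\]
The first bracket equals $b^{-1}G_\kappa[u(b\,\cdot)]$, and Young's inequality concludes the proof.
\end{proof}

Bloch walls attain this bound asymptotically.

\begin{lem}[Upper bound]\label{le:upper}
Let $u\in BV(\T^2_L;\{\pm1\})$ have a smooth jump set with a tubular neighborhood of radius $r_0$. For $\kappa$ small depending only on $r_0$, and for all $\tau\ge0$, there is $m\in H^1(\T^2_{bL};\S^2)$ with $\nabla'\cdot m'=0$ such that
\[
\frac{\pi b}{2\kappa}\Phi[m]\le G[u]+C\kappa\rho[u],\qquad\fint|m(b\,\cdot)-ue_3|\le\frac Cb\rho[u].
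\]
Here $C$ depends only on $r_0$.
\end{lem}

\begin{proof}
In this proof, constants may depend on $r_0$. Let $U=u(\cdot/b)$, $\rho=\rho[U]=\rho[u]/b$ and $R=(1+\tau)/\kappa$. Let $\zeta$ be the signed distance to the jump set of $U$, positive on $\{U=1\}$. For small $\kappa$ we have $4R\le r_0b/2$. On $\{|\zeta|\le4R\}$ we then have $|\nabla^2\zeta|\lesssim1/b$, and the Jacobian of normal coordinates is $1+O(|\zeta|/b)$.

Define an odd function $\vartheta$ by $\sin\vartheta=\tanh$ on $[0,1/\kappa]$, by $\vartheta=\pi/2$ on $[1/\kappa+1,\infty)$, and by linear interpolation in between. Set
\[
m:=\sin\vartheta(\zeta)\,e_3+\cos\vartheta(\zeta)\,\nabla^\perp\zeta .
\]
Then $m'$ is divergence free and $\fint|m-Ue_3|\lesssim\rho$. Since $|\nabla m|^2=\vartheta'(\zeta)^2+\cos^2\vartheta(\zeta)\,|\nabla^2\zeta|^2$, the local part of $\Phi[m]$ is at most $\rho(4+Ce^{-1/\kappa}+C/b)$.

Let $|z|\le R$ and $|\zeta(x)|\le3R$. Then $\zeta(x+z)=\zeta(x)+z\cdot n+O(R^2/b)$, where $n=\nabla\zeta(x)$ is constant along normals. The function $\sin\vartheta$ is bounded and monotone, and it differs from $\tanh$ by $O(e^{-1/\kappa})$ in $L^1(\R)$. Integrating $|\delta_zm_3|^2$ along a normal therefore gives $g(z\cdot n)+O(R^2/b+e^{-1/\kappa})$. Hence
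\[
W_{m_3}(r)\ge\rho\big(w(r)-CR^2/b-Ce^{-1/\kappa}\big)\qquad\text{for }r\le R .
\]
We use this on $(\kappa,R)$. Note that $\int_\kappa^\infty(r^2+\tau^2)^{-1}\dd r\lesssim(\kappa+\tau)^{-1}$, that $R^2/b\lesssim(\kappa+\tau)\kappa^{-3}e^{-2\pi/\kappa}$, and that $\int_0^\kappa w\,r^{-2}\dd r\le\kappa$. For $r\ge R$ we use instead $W_{m_3}\ge W_U-C\rho$ and $W_U\le2r\rho$. Together with \eqref{wint}, this yields
\[
\int_0^\infty\frac{W_{m_3}}{r^2+\tau^2}\dd r\ge2\rho\log\frac R{c_0\Lambda}+\int_R^\infty\frac{W_U}{r^2}\dd r-C\kappa\rho .
\]
It follows that $\Phi[m]\le\frac{2\kappa}{\pi b}G_{R/b}[u]+C\kappa^2\rho$. Since $G_{R/b}\le G$, the lemma is proved.
\end{proof}

\section{Proofs for the limit energy $G$}\label{sec:G}

\subsection{Two identities}

For $k\ge0$ and $0<r\le1$ we define
\begin{align*}
a(k)&:=\frac{1+\cos k}2\int_0^\infty\frac{\mu^2\dd\mu}{(1+\cosh\mu)(k^2+\mu^2)},&
\nu(r)&:=\frac r2\int_0^\infty\frac{\mu^2\cosh(\mu(1-r))}{1+\cosh\mu}\dd\mu,\\
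a_1(k)&:=\frac{\pi^2}2\,\frac{1+\cos k}{k^2-\pi^2},&
\nu_1(r)&:=-\frac{\pi^2}2\,r\cos\pi r,
\end{align*}
with $a_1(\pi)=0$. We have $a(0)=1$ and $a_1(0)=-1$. Furthermore, $a_1(k)\ge0$ for $k\ge\pi$, and
\begin{equation}\label{asinc}
a(k)\gtrsim\frac{1+\cos k}{1+k^2}\gtrsim\sinc^2k .
\end{equation}
The remaining properties that we need are proved in Lemma~\ref{le:nu}: on $(0,1)$,
\begin{equation}\label{nu}
\nu\gtrsim1,\qquad\nu+\nu_1>0,\qquad\nu(r)=r^{-2}+O(r),\qquad\int_0^1r(\nu-r^{-2})\dd r=\log c_0 .
\end{equation}

\begin{lem}\label{le:id}
For $u\in BV(\T^2_L;[-1,1])$ and $0<\delta<1$,
\begin{equation}\label{id1}
G_\delta[u]=-\fint u^2+\sum_ka(|k|)|\widehat u_k|^2+\frac12\int_\delta^1\nu B_u\dd r+O(\delta^3\rho[u]).
\end{equation}
Moreover,
\begin{equation}\label{id2}
\rho[u]=\fint u^2+\sum_ka_1(|k|)|\widehat u_k|^2+\frac12\int_0^1\nu_1B_u\dd r .
\end{equation}
\end{lem}

\begin{proof}
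We start from the elementary formula
\[
\int_0^1\sinc(kr)\,r\cosh(\mu(1-r))\dd r=\frac{\cosh\mu-\cos k}{k^2+\mu^2}.
\]
Up to the factor $1+\cosh\mu$, the right hand side is the multiplier used in \cite{R1}. The formula implies
\[
\frac{k^2}{k^2+\mu^2}+\frac{\mu^2(1+\cos k)}{(1+\cosh\mu)(k^2+\mu^2)}
=\frac2{1+\cosh\mu}+\int_0^1(1-\sinc kr)\frac{\mu^2r\cosh(\mu(1-r))}{1+\cosh\mu}\dd r .
\]
Integrating over $\mu\in(0,\infty)$ and dividing by $2$, we get
\begin{equation}\label{cert}
\frac\pi4k+a(k)=1+\int_0^1(1-\sinc kr)\,\nu(r)\dd r .
\end{equation}
Since $\frac\pi4k=\int_0^\infty(1-\sinc kr)r^{-2}\dd r$, it follows from \eqref{W} that
\[
\frac12\int_1^\infty\frac{W_u}{r^2}\dd r=\fint u^2-\sum_ka(|k|)|\widehat u_k|^2+\frac12\int_0^1(\nu-r^{-2})W_u\dd r .
\]
By \eqref{nu}, we also have $\rho[u]\log c_0=\frac12\int_0^1(\nu-r^{-2})(B_u+W_u)\dd r$. Inserting both identities into \eqref{Gd} gives \eqref{id1}, with the remainder $\frac12\int_0^\delta(\nu-r^{-2})B_u\dd r=O(\delta^3\rho[u])$.

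Direct integration gives $\int_0^1(1-\sinc kr)\nu_1\dd r=1+a_1(k)$ and $\int_0^1r\nu_1\dd r=1$. Together with \eqref{W}, this proves \eqref{id2}.
\end{proof}

On $\T^2_2$ every nonzero frequency satisfies $|k|\ge\pi$. For $v\in BV(\T_2^2;[-1,1])$ and $\theta\in[0,1]$, the combination
\begin{equation}\label{id3}
\begin{aligned}
G_\delta[v]+\theta\rho[v]={}&(\theta-1)\fint v^2+\sum_k(a+\theta a_1)(|k|)\,|\widehat v_k|^2\\
&+\frac12\int_\delta^1(\nu+\theta\nu_1)B_v\dd r+O(\delta^3\rho[v])
\end{aligned}
\end{equation}
therefore has weights $a+\theta a_1\ge0$ and $\nu+\theta\nu_1>0$.

\begin{cor}\label{co}
Let $u\in BV(\T^2_L;[-1,1])$. Then
\begin{align}
G_\delta[u]&\ge-\frac1s-\rho[u]\big(\log s+C\delta^3\big)&&\text{for }\delta<\tfrac12\le s\le2,\label{co1}\\
G_\delta[u]&\ge\rho[u]\Big(\log\frac2{eL}-C\frac{\delta^3}{L^3}\Big)&&\text{for }\delta<\min\{1,\tfrac L2\}.\label{co2}
\end{align}
\end{cor}

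\begin{proof}
For \eqref{co1}, combine \eqref{scal} with \eqref{id1}. For \eqref{co2}, combine \eqref{scal} for $s=L/2$ with \eqref{id3} for $\theta=1$.
\end{proof}

If $u\in\mathcal S$, then a segment of length less than $1$ meets at most one wall, so that $B_u=0$ on $(0,1)$. Moreover, $\widehat u_k=0$ unless $|k|$ is an odd multiple of $\pi$, and $a$ vanishes at these points. Hence $G[u]=-1$. By \eqref{scal},
\begin{equation}\label{Gstripe}
G[u]=-\frac1s\log(es)\qquad\text{for a stripe pattern $u$ of width }s .
\end{equation}

\subsection{Rigidity and proof of Theorem \ref{th:G}}

The equality case on a torus could be treated with the rigidity lemma of \cite{R1}. For Theorem~\ref{th:stripes} we need a local version, which we now prove. For measurable $u:\R^2\to[-1,1]$, let
\begin{align*}
T_u&:=\int_0^1\!\int_0^1\!\fint_{\S^2}\Big(|\delta_{\sigma r\omega'}u|+|\delta_{r\omega'}u-\delta_{\sigma r\omega'}u|-|\delta_{r\omega'}u|\Big)\dd\omega\dd\sigma\dd r,\\
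X_u&:=1-u^2+T_u+\Big|\fint_{\S^2}u(\cdot+\omega')\dd\omega\Big|^2 .
\end{align*}
Both functions are nonnegative, and they depend continuously on $u$ in $L^1_{\rm loc}$. For periodic $u$, the average over $x$ of the integrand of $T_u$ is at most $\fint|r\omega'\cdot\nabla u|-\frac12\fint|\delta_{r\omega'}u|^2$. The spherical mean in $X_u$ has the Fourier multiplier $\sinc|k|$. Hence, by \eqref{asinc},
\begin{equation}\label{X}
\fint T_u\le\frac12\int_0^1B_u\dd r,\qquad
\fint X_u\lesssim\fint(1-u^2)+\sum_ka(|k|)|\widehat u_k|^2+\int_0^1B_u\dd r .
\end{equation}

\begin{lem}\label{le:rigid}
If $u=\pm1$ and $T_u=0$ a.e., then $u(x)=U(x\cdot n)$ for some $n\in\S^1$ and some $U$ whose jumps are at least $1$ apart. If $X_u=0$ a.e., then $u\in\mathcal S$.
\end{lem}

\begin{proof}
Fix an open disk of diameter $1$, and let $A$ be the subset of this disk where $u=1$. Since $T_u=0$, for a.e.\ pair of points in $A$, almost every point of the segment between them lies in $A$. Applying this twice, we see that for a.e.\ triple of points in $A$ the triangle they span lies in $A$ up to a null set. By continuity, this holds for all triples in the support of $\one_A$. Thus $A$ is convex up to a null set, and the same is true of its complement in the disk. Consequently $u$ is constant in the disk or jumps across a single chord.

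Since the disk was arbitrary, the jump set consists of complete lines at mutual distance at least $1$. These lines are parallel, which proves the first claim.

If $X_u=0$, then in addition $\int_{s-1}^{s+1}U=0$ for all $s$. So $U$ is $2$-periodic and not constant. It has exactly two jumps per period, and they are at distance $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:G}]
Letting $\delta\to0$ in \eqref{id1} gives $G[u]\ge-1$. In the case of equality, \eqref{X} shows that $X_u=0$, so $u\in\mathcal S$. The converse is \eqref{Gstripe}. This proves (i), and (ii) follows from \eqref{co2}.

For (iii), let $s=L/2$, $\theta=\log(1/s)\in[0,1)$ and $v=u(s\,\cdot)$. By \eqref{scal} and \eqref{id3},
\[
sG[u]=G[v]+\theta\rho[v]\ge\theta-1 .
\]
By \eqref{Gstripe}, the stated patterns attain this bound. If equality holds, then $v$ is not constant and $B_v=0$ on $(0,1)$. By Lemma~\ref{le:rigid}, $v=U(x\cdot n)$, and every nonzero period of $U$ has modulus at least $2$. Since $2n_1$ and $2n_2$ are periods of $U$, the vector $n$ is parallel to a coordinate axis, and $v\in\mathcal S$.
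\end{proof}

\subsection{Approximation by smooth domains}

\begin{lem}\label{le:dense}
Let $u\in BV(\T^2_L;\{\pm1\})$ with $G[u]<\infty$. Then there are $u_j\in BV(\T^2_L;\{\pm1\})$ with smooth jump sets such that $u_j\to u$ in $L^1$ and $\limsup G[u_j]\le G[u]$.
\end{lem}

\begin{proof}
Let $v$ be a standard mollification of $u$ at scale $\eps$, and let $v_s=\sign(v-s)$. We write $\rho=\rho[u]$ and denote the average over $s\in(-1,1)$ by $\langle\cdot\rangle$. By the coarea and layer cake formulas,
\[
\langle\rho[v_s]\rangle=\rho[v]\le\rho,\qquad\Big\langle\fint|v_s-u|\Big\rangle=\fint|v-u|\lesssim\eps\rho,
\]
and
\[
\widetilde B(r):=\langle B_{v_s}(r)\rangle=2\fint_{\S^2}\fint\big(|r\omega'\cdot\nabla v|-|\delta_{r\omega'}v|\big).
\]
The same formula with $u$ in place of $v$ gives $B_u$. It follows that
\[
\widetilde B(r)\le B_u(r)+C\eps\rho,\qquad\widetilde B(r)\lesssim r^2\fint|\nabla^2v|\lesssim\frac{r^2\rho}\eps .
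\]
For fixed $z$, we have $\eps^{-1}\delta_{\eps z}v\to z\cdot\nabla u$ in the sense of distributions as $\eps\to0$. Lower semicontinuity of the total variation and Fatou's lemma give $\eps^{-1}\widetilde B(\eps r)\to0$ for every $r>0$. By dominated convergence, with the majorant $C\rho\min\{1,r^{-2}\}$,
\[
\int_0^\infty(\widetilde B-B_u)_+(r)\frac{\dd r}{r^2}=\int_0^\infty\frac{(\widetilde B-B_u)_+(\eps r)}\eps\frac{\dd r}{r^2}\to0 .
\]
The second line of \eqref{Gd} now yields
\[
\Big\langle G[v_s]+\eps^{-1/2}\fint|v_s-u|\Big\rangle\le G[u]+o(1).
\]
By Sard's theorem there is a regular value $s$ of $v$ for which the expression in brackets is at most $G[u]+o(1)$. Since $G\ge-1$, these functions $v_s$ converge to $u$ and have the required properties.
\end{proof}

\section{Stray field estimates and reduction of the full energy}\label{sec:red}

For $m\in H^1(\T^2_\ell\times(0,t);\S^2)$, consider the slices $u_z:=m_3(S\,\cdot,z)$. They belong to $H^1(\T^2_L)$ for a.e.\ $z\in(0,t)$. In this section and the next, $\langle\cdot\rangle$ denotes the average over $z$. We set
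\[
\bar\rho:=\langle\rho[u_z]\rangle,\qquad\Delta:=\fint\Big(\frac{|\nabla m|^2}{Q-1}+|m'|^2\Big)-\frac{4\bar\rho}b .
\]
By \eqref{D}, we have $\Delta\ge0$.

\begin{proposition}[Reduction of the energy]\label{pr:red}
For $\kappa$ smaller than a universal constant,
\begin{gather}
I[m]\ge\langle G_\kappa[u_z]\rangle-C\eta\bar\rho+\frac{b\Delta}{2\kappa},\label{red1}\\
\fint|m-\overline m_3e_3|^2\lesssim e^{-2\pi/\kappa}(\bar\rho+b\Delta).\label{red2}
\end{gather}
If $m$ is independent of $x_3$ and $\nabla'\cdot m'=0$, then $I[m]=\frac{\pi b}{2\kappa}\Phi[m(\cdot/\sqrt{Q-1})]$.
\end{proposition}

\begin{proof}
We measure lengths in units of $(Q-1)^{-1/2}$, so that the film is $\Omega=\T^2_{bL}\times(0,\tau)$. Put
\[
M:=\fint\big(|\nabla'm|^2+|m'|^2\big),\qquad V:=\fint|\partial_3m|^2 .
\]
Then $M+V=4\bar\rho/b+\Delta$. Since $|m|=1$ and $(Q-1)^{-1}=\kappa/\tau$,
\begin{equation}\label{Iexact}
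\frac{2\kappa}{\pi b}I[m]=M+V+\frac\kappa\tau\Big(\frac1{|\Omega|}\int|h[m]|^2-\fint m_3^2\Big).
\end{equation}

\emph{Step 1: The field of the averaged normal component.} Let $u=\overline m_3$ and $h_0=h[ue_3]$. For $0<z<\tau$, its Fourier coefficients are
\[
\widehat h_{0,3}=-\frac{e^{-|k|(\tau-z)}+e^{-|k|z}}2\,\widehat u_k,\qquad
\widehat h_0'=-\frac{ik}{|k|}\,\frac{e^{-|k|(\tau-z)}-e^{-|k|z}}2\,\widehat u_k,
\]
with $\widehat h_0'=0$ for $k=0$. We use $\int|h_0|^2=-\int_\Omega h_{0,3}u$ and the identity
\[
1-\frac{1-e^{-\tau k}}{\tau k}=\frac{2\tau}\pi\int_0^\infty\frac{1-\sinc kr}{r^2+\tau^2}\dd r .
\]
Together with \eqref{W}, they give
\begin{equation}\label{h0}
\frac1{|\Omega|}\int|h_0|^2=\fint u^2-\frac\tau\pi\int_0^\infty\frac{W_u}{r^2+\tau^2}\dd r .
\end{equation}
A divergence free in-plane component that is independent of $x_3$ creates no field. Thus \eqref{h0} proves the last assertion of the proposition. The formulas for $h_0$ also show that $\overline{h_0'}=0$ and that
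\begin{equation}\label{h1}
\fint_\Omega|h_0+ue_3|^2\lesssim\sum_k\min\{1,\tau^2|k|^2\}|\widehat u_k|^2\lesssim W_u(\tau)\le2\tau\rho[u]\lesssim\tau M .
\end{equation}

\emph{Step 2: Variation across the film.} Let $Z^2:=\tau^{-1}\fint|m-\overline m|^2$. We claim that
\begin{equation}\label{Z}
Z^2\lesssim\min\{\tau V,\sqrt{MV}\}.
\end{equation}
The first bound is Poincar\'e's inequality. For the second, note that
\[
|m_3-u|^2\le2\int_0^\tau|\partial_3m_3|\dd z\le2\int_0^\tau|m'||\partial_3m|\dd z .
\]
Moreover, $\fint|m'-\overline m'|^2$ is bounded both by $M$ and by $\tau^2V$, and hence by $\tau\sqrt{MV}$. This proves \eqref{Z}. Since $b\sim(1+\tau)e^{2\pi/\kappa}$, we also obtain \eqref{red2}.

\emph{Step 3: The lower bound.} The map $m\mapsto-h[m]$ is an orthogonal projection. Therefore
\[
\int|h[m]|^2\ge\int|h_0|^2-2\int_\Omega h_0\cdot(m-ue_3)=\int|h_0|^2-2\int_\Omega(h_0+ue_3)\cdot(m-\overline m).
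\]
The equality holds because $h_0'$ and $m_3-u$ have zero average in $z$. We insert this into \eqref{Iexact} and use \eqref{h0}, \eqref{h1}, the identity $\fint m_3^2=\fint u^2+\fint|m_3-u|^2$, and Jensen's inequality $W_u\le\langle W_{m_3(\cdot,z)}\rangle$. The result is
\[
\frac{2\kappa}{\pi b}I[m]\ge\langle\Phi[m(\cdot,z)]\rangle+V-C\kappa\big(\sqrt M\,Z+Z^2\big).
\]
By \eqref{Z} and Young's inequality, the last term is at most
\[
\tfrac12V+C\big(\kappa^2+\min\{\kappa^{4/3},\kappa^2\tau\}\big)M=\tfrac12V+C\kappa\eta M .
\]
Let $D_z$ be the quantity \eqref{D} for the slice $m(\cdot,z)$. Then $M=4\bar\rho/b+\langle D_z\rangle$ and $\Delta=V+\langle D_z\rangle$. Applying Proposition~\ref{pr:lower} to each slice, we find for small $\kappa$ that
\[
\frac{2\kappa}{\pi b}I[m]\ge\frac{2\kappa}{\pi b}\big(\langle G_\kappa[u_z]\rangle-C\eta\bar\rho\big)+\frac\Delta2 .
\]
This implies \eqref{red1}.
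\end{proof}

\section{Proofs for the full energy $E$}\label{sec:proofs}

By \eqref{red1} and \eqref{co1}, there is a universal constant $C_1$ such that
\begin{equation}\label{master}
I[m]\ge-\frac1s-\bar\rho\,(\log s+C_1\eta)+\frac{b\Delta}{2\kappa}\qquad\text{for }\tfrac12\le s\le2 .
\end{equation}
The choice $s=\frac12$ and \eqref{red2} give, for small $\kappa$,
\begin{equation}\label{apriori}
\bar\rho\lesssim I[m]+2,\qquad\fint|m-\overline m_3e_3|^2\lesssim e^{-2\pi/\kappa}(I[m]+2).
\end{equation}
In the other direction, suppose that a stripe pattern of width $s\ge1/e$ fits $\T^2_L$. Then Lemma~\ref{le:upper}, the last assertion of Proposition~\ref{pr:red} and \eqref{Gstripe} give
\begin{equation}\label{trial}
\min I\le-\frac1s\log(es)+C\kappa .
\end{equation}

\subsection{Proof of Theorem \ref{th:energy}}

The lower bound is \eqref{master} with $s=e^{-C_1\eta}$. For $L\le2$, the upper bound follows from $I[e_3]=0$. For $L>2$, let $N$ be an integer nearest to $L/2$ and use \eqref{trial} with $s=L/(2N)\in[\frac12,\frac32]$. Then $|s-1|\lesssim1/L$, and $-s^{-1}\log(es)=-1+O((s-1)^2)$. If $L/2=|j|$ with $j\in\Z^2$, we can instead take $s=1$ and the normal $j/|j|$. \qed

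\subsection{Proof of Theorem \ref{th:stripes}}

For fixed small $\theta>0$, the choices $s=e^{\pm\theta}$ in \eqref{master} give
\[
\frac{1-e^{-\theta}}\theta\le\liminf\bar\rho_n\le\limsup\bar\rho_n\le\frac{e^\theta-1}\theta .
\]
Hence $\bar\rho_n\to1$, which is the first claim.

By \eqref{red1}, \eqref{id1}, \eqref{nu} and \eqref{X}, together with $\int_0^\kappa B_u\dd r\le\kappa^2\rho[u]$, the slices $u_z$ of $m_n$ satisfy
\[
\Big\langle\fint X_{u_z}\Big\rangle\lesssim I[m_n]+1+C\eta_n\bar\rho_n\to0 .
\]
Let $v_n=\overline m_{n,3}(S_n\,\cdot)$. We have $\fint|X_u-X_v|\lesssim\fint|u-v|$, so \eqref{apriori} implies $\fint X_{v_n}\to0$. Moreover, $\rho[v_n]\le\bar\rho_n$. By \eqref{apriori} again, it suffices to show that $\fint d_n\to0$, where
\[
d_n(x):=\inf_{U\in\mathcal S}\fint_{\{|y-x|<R\}}|v_n-U|\dd y .
\]

Suppose that $\fint d_n\ge\theta>0$ along a subsequence. Since $d_n\le2$, the set $\{d_n\ge\theta/2\}$ has relative measure at least $\theta/4$. By Chebyshev's inequality, it contains a point $x_n$ with
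\[
\int_{\R^2}e^{-|y-x_n|}|\nabla v_n|\dd y\lesssim\frac1\theta,\qquad
\int_{\R^2}e^{-|y-x_n|}X_{v_n}\dd y\lesssim\frac1\theta\fint X_{v_n}\to0 .
\]
A subsequence of $v_n(x_n+\cdot)$ then converges in $L^1_{\rm loc}$ to a function $v$ with $X_v=0$. By Lemma~\ref{le:rigid}, $v\in\mathcal S$. This contradicts $d_n(x_n)\ge\theta/2$. \qed

\subsection{Proof of Theorem \ref{th:onset}}

Let $L\le L_*:=2/e-\theta$. Regarding $m$ as a function on a torus whose side is a multiple of $\ell$ does not change $I[m]$. We may thus assume that $L\in[L_*/2,L_*]$. For small $\kappa$, \eqref{red1} and \eqref{co2} give
\[
I[m]\ge\frac{\bar\rho}2\log\frac2{eL_*}+\frac{b\Delta}{2\kappa}.
\]
Hence $I[m]\le0$ forces $\bar\rho=\Delta=0$. By the definition of $\Delta$, this means $m\equiv\pm e_3$.

For $2/e+\theta\le L\le2$, we use \eqref{trial} with $s=L/2$. For $L>2$, we use it with the value $s\in[\frac12,\frac32]$ from the proof of Theorem~\ref{th:energy}. In both cases $-s^{-1}\log(es)$ is bounded above by a negative constant that depends only on $\theta$. So $\min I<0$ for small $\kappa$. \qed

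\subsection{Proof of Theorem \ref{th:gamma}}

Let $s_n=L_n/L\to1$, and let $v_{n,z}:=m_{n,3}(\ell_n\cdot/L,z)$. This is the slice $u_z$ of $m_n$, rescaled by $s_n$. If $I[m_n]$ is bounded, then by \eqref{apriori} the functions $\langle v_{n,z}\rangle$ are bounded in $BV(\T^2_L)$, and $\fint|m_n-\overline m_{n,3}e_3|^2\to0$. Since $|m_n|=1$, item (i) follows.

For (ii) we may assume that $I[m_n]$, and hence $\bar\rho_n$, is bounded. Fix $\delta\in(0,1)$. By \eqref{red1}, the monotonicity of $G_\delta$ in $\delta$ and \eqref{scal},
\[
I[m_n]\ge\langle G_{\delta s_n}[u_z]\rangle-o(1)=s_n^{-1}\langle G_\delta[v_{n,z}]\rangle-o(1).
\]
In the first line of \eqref{Gd}, the integral is Lipschitz continuous in $L^1$ and the coefficient of $\rho$ is positive. Moreover, $\liminf\langle\rho[v_{n,z}]\rangle\ge\rho[u]$ by convexity and lower semicontinuity. Thus $\liminf I[m_n]\ge G_\delta[u]$, and we let $\delta\to0$.

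For (iii) we may assume that $G[u]<\infty$. By Lemma~\ref{le:dense} and a diagonal argument, we may further assume that $u$ has a smooth jump set. We apply Lemma~\ref{le:upper} to $u(\cdot/s_n)$ and extend the resulting map constantly in $x_3$. The claim follows from the last assertion of Proposition~\ref{pr:red}, because $G[u(\cdot/s_n)]\to G[u]$ by \eqref{scal}. \qed

\subsection{Proof of Theorem \ref{th:F}}

Let $\tau=0$ and $\kappa=4\lambda/|\log\eps|$. Then $b=\Lambda(0)\eps^{-\lambda_c/\lambda}$, and we set
\[
L:=\frac1{\eps b}=\frac{2e^\gamma}{\pi^2}\,\eps^{\frac{\lambda_c-\lambda}\lambda}.
\]
Since $\sum_k|k||\widehat u_k|^2=\frac2\pi\int_0^\infty W_ur^{-2}\dd r$, we have
\[
F_{\eps,\lambda}[m]=\frac1{2\eps}\Phi[m(\eps\,\cdot)]=\frac{4\lambda L}{\pi|\log\eps|}\,I_0[m],\qquad I_0[m]:=\frac{\pi b}{2\kappa}\Phi[m(\eps\,\cdot)].
\]
By Proposition~\ref{pr:lower} and \eqref{D}, the functional $I_0$ satisfies \eqref{red1} and \eqref{red2} with a single slice, with $\eta=\kappa$ and with $\Delta=D$. Lemma~\ref{le:upper} applies to it as well. These are the only properties of $I$ used in this section, so Theorems~\ref{th:energy}--\ref{th:gamma} hold for $I_0$.

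Item (i) is now Theorem~\ref{th:energy}. For $\lambda=\lambda_c(1+\beta/|\log\eps|)$ we have $L\to2e^{\beta+\gamma}/\pi^2$, and this limit equals $2/e$ exactly for $\beta=\beta_c$. Items (ii) and (iii) therefore follow from Theorems~\ref{th:gamma} and~\ref{th:onset}. \qed

\appendix
\section{Appendix}

We collect the elementary properties of $\Lambda$ and $\nu$ that were used above.

\begin{lem}\label{le:Lambda}
We have $g(x)=4(x\coth x-1)$ and $w(r)\le\min\{2r,r^2\}$. The limit in \eqref{Lambda} exists, and \eqref{Lambdalim} and \eqref{wint} hold.
\end{lem}

\begin{proof}
With $y'=y+x$, we have
\[
(\tanh y'-\tanh y)^2=2(\tanh y'-\tanh y)\coth x-\sech^2y'-\sech^2y .
\]
Integration in $y$ gives the formula for $g$. It implies $4|x|-4\le g(x)\le\min\{4|x|,\frac43x^2\}$, and hence $2r-4\le w(r)\le\min\{2r,r^2\}$. In particular,
\[
\Big|\frac{w(r)}{r^2+\tau^2}-\frac2r\Big|\le\frac4{r^2}+\frac{2\tau^2}{r^3}.
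\]
This proves the existence of the limit and the expansion in \eqref{wint}. For $R=1+\tau$, the integral in \eqref{wint} lies in $[0,4]$, so $\Lambda\sim1+\tau$. Continuity of $\Lambda$ follows by dominated convergence.

Comparing $w$ with $2r$ gives $0\le\log(c_0\Lambda(\tau)/\tau)\le\pi/\tau$. This yields the limit for $\tau\to\infty$.

For $\tau=0$ we integrate by parts, using $(rw)'=g$, and insert the expansion $(r\coth r-1)/r^2=\sum_{n\ge1}2/(r^2+\pi^2n^2)$. With $\varphi(s)=\frac2\pi\arctan(1/s)$, this gives
\[
\int_0^R\frac w{r^2}\dd r=-1+2\sum_{n\ge1}\frac1n\,\varphi\Big(\frac{\pi n}R\Big)+o(1)=-1+2\log\frac R\pi+2\gamma+o(1).
\]
In the last step we compared the sum with $\sum_{n\le R/\pi}1/n$. The difference converges to $\int_0^\infty(\varphi-\one_{(0,1)})\,s^{-1}\dd s$, which vanishes because $\varphi(1/s)=1-\varphi(s)$. Hence $c_0\Lambda(0)=\pi e^{1/2-\gamma}$, that is, $\Lambda(0)=\frac12\pi^2e^{-\gamma}$.
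\end{proof}

\begin{lem}\label{le:nu}
The function $\nu$ satisfies \eqref{nu}.
\end{lem}

\begin{proof}
For $|c|<1$, Euler's beta integral gives
\[
\int_0^\infty\frac{\cosh c\mu}{1+\cosh\mu}\dd\mu=\int_0^\infty\frac{x^c}{(1+x)^2}\dd x=\frac{\pi c}{\sin\pi c}.
\]
Differentiating twice, we find
\[
\nu(r)=\frac1{r^2}+\frac r2\psi''(r),\qquad\psi(r):=\frac{\pi(1-r)}{\sin\pi r}-\frac1r .
\]
The function $\psi$ is analytic near $[0,1]$, so $\nu=r^{-2}+O(r)$. Since $\nu$ is positive and continuous on $(0,1]$, it follows that $\nu\gtrsim1$.

We have $\psi(1)=0$ and $\psi'(1)=1$. By the symmetry $r\mapsto1-r$,
\[
\int_0^1\psi\dd r=\lim_{\delta\to0}\Big(\frac12\int_\delta^{1-\delta}\frac{\pi\dd r}{\sin\pi r}+\log\delta\Big)=\log\frac2\pi .
\]
Therefore
\[
\int_0^1r(\nu-r^{-2})\dd r=\frac12\psi'(1)-\psi(1)+\int_0^1\psi\dd r=\frac12+\log\frac2\pi=\log c_0 .
\]
Finally, $\nu_1\ge0$ on $[\frac12,1]$. For $r<\frac12$, the function $2\nu(r)/r$ is at least its value at $r=\frac12$, which is $\pi^3/2$. Since $\pi^3/2>\pi^2\ge2|\nu_1(r)|/r$, we conclude that $\nu+\nu_1>0$.
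\end{proof}

\end{document}
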